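\documentclass{article}

\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{nota}{Notation}

\begin{document}

\title{Sharp constants and uniqueness of extremizers for the Radon transforms of every semisimple Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}
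\maketitle

\begin{abstract}
Any two flag manifolds of a real semisimple Lie group are linked by a Radon transform. The $k$-plane transform and the light ray transform of Minkowski space are examples. For every such group we prove that these transforms and their multilinear versions have norm one at the invariant exponents, and for simple groups we identify all extremizers. Between generalized Grassmannians we find every $L^p$-$L^q$ inequality that holds, and show that each has constant one.
\end{abstract}

\section{Introduction}

Let $G$ be a connected real semisimple Lie group with finite center and no compact factors, and let $K$ be a maximal compact subgroup. All parabolic subgroups below contain one fixed minimal parabolic subgroup. If $P$ is parabolic, the flag manifold $G/P$ carries a unique $K$-invariant probability measure $\nu_P$. For $g\in G$ let $J_P(g,\cdot)$ be the density of $g_*\nu_P$ with respect to $\nu_P$; this is the Poisson kernel of $G/P$. Let $\varrho_P$ be the sum, with multiplicities, of the restricted roots in the nilradical of $P$.

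Fix parabolic subgroups $P_1,\ldots,P_m$ containing a parabolic subgroup $Q\neq G$, and let $\pi_j:G/Q\to G/P_j$ be the projections. We abbreviate $\nu_Q,J_Q$ to $\nu,J$, and the subscript $P_j$ to $j$. When $m=2$ the Radon transform is
$$Tf(x)=\int_{\pi_2^{-1}(x)}f\circ\pi_1,\qquad x\in G/P_2,$$
where the fiber has its invariant probability measure. We study the inequality
\begin{equation}\label{main}
\int_{G/Q}\prod_{j=1}^m (f_j\circ\pi_j)^{c_j}\,d\nu\le A\prod_{j=1}^m\Big(\int_{G/P_j}f_j\,d\nu_j\Big)^{c_j},\qquad f_j\ge0 .
\end{equation}
For $m=2$ it says that $T$ maps $L^p$ to $L^q$ with norm at most $A$, where $c_1=1/p$ and $c_2=1-1/q$. Constant functions show that $A\ge1$. Positive exponents $c_j$ are called \emph{invariant} if
\begin{equation}\label{inv}
\sum_{j=1}^m c_j\varrho_j=\varrho_Q .
\end{equation}

\begin{defn}
A tuple $(f_j)$ of nonzero nonnegative integrable functions is an extremizer of \eqref{main} if it gives equality when $A$ is the least admissible constant.
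\end{defn}

Take $G=SL_{n+1}(\R)$, with $G/P_1$ the lines and $G/P_2$ the subspaces of dimension $k+1$. Then $T$ is the $k$-plane transform in elliptic space, and \eqref{inv} gives the endpoint $p=\frac{n+1}{k+1}$, $q=n+1$ of the estimates of Drury \cite{D84} and Christ \cite{C84}. Baernstein and Loss \cite{BL} conjectured the sharp constant. Christ \cite{C11} found the constant and all extremizers for $k=n-1$. For general $k$, Drouot \cite{Dr} found the constant and Flock \cite{F} all extremizers. In convex geometry the inequality goes back to Busemann and Straus \cite{BS} and Grinberg \cite{Gr}. Rubin \cite{R} discusses the corresponding problem for two Grassmannians, and Dann, Paouris and Pivovarov \cite{DPP} treat related functionals on flags of subspaces.

These proofs depend on rearrangement in a vector space. Outside type $A$ we know of no simple group for which the sharp constant had been found. Finiteness has been studied in particular cases and through general criteria \cite{W,TW,Ge}, but we know of no proof covering all groups. We prove the following.

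\begin{thm}\label{mainthm}
For invariant exponents, \eqref{main} holds with $A=1$. If $G$ is simple and $Q\ne P_j\ne G$ for every $j$, then $(f_j)$ is an extremizer if and only if
$$f_j=a_jJ_j(g,\cdot),\qquad j=1,\ldots,m,$$
for some constants $a_j>0$ and a single element $g\in G$.
\end{thm}

The element $g$ accounts for the symmetries. Set $(g\cdot f_j)(x)=J_j(g,x)f_j(g^{-1}x)$. This preserves the right side of \eqref{main}, and under \eqref{inv} it preserves the left side too.

Our starting point is an idea of Frank and Lieb \cite{FL}: move the center of mass of an extremizer to the origin, and test the second variation on the coordinate functions. That argument needs an extremizer, whereas here even the finiteness of $A$ is not known at the outset. We turn it into a random flow, along which the entropy form \cite{CC} of \eqref{main} is almost monotone. The flow is a version of Eldan's stochastic localization \cite{E}, and is related to Lehec's proof of the Brascamp--Lieb inequality \cite{Le}. The new feature is a feedback term that holds the center of mass near the origin (\S2.2). The same flow identifies the extremizers (\S2.3). In particular, the theorems of Christ, Drouot and Flock are obtained without symmetrization. Christ asked for a flow approach to the Radon transform; see Galanos \cite{Ga}.

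When $P$ is maximal, $G/P$ is called a generalized Grassmannian. For these we determine all admissible exponents in Section 3.

\begin{thm}\label{polytope}
Let $P_1,\ldots,P_m$ be distinct maximal parabolic subgroups, let $Q$ be their intersection, and let $c_j\ge0$. Then \eqref{main} holds with some finite $A$ if and only if
\begin{equation}\label{cond}
\sum_{j=1}^m c_j\ip{\varrho_i}{\varrho_j}\le|\varrho_i|^2\qquad\text{for } i=1,\ldots,m,
\end{equation}
and in that case it holds with $A=1$.
\end{thm}

\begin{cor}\label{radon}
Let $G$ be simple, let $P_1\ne P_2$ be maximal, and let $Q=P_1\cap P_2$. There is exactly one invariant pair $(p,q)$. The transform $T$ maps $L^r$ to $L^s$ if and only if $(1/r,1/s)$ lies in the convex hull of $(0,0)$, $(0,1)$, $(1,1)$ and $(1/p,1/q)$, and then its norm is one. A complex function $f$ satisfies $\|Tf\|_q=\|f\|_p$ if and only if $f=aJ_1(g,\cdot)^{1/p}$ with $a\in\C$ and $g\in G$.
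\end{cor}

Here are some invariant pairs, computed from \eqref{inv}. In the second and third rows $k\ge2$, and in the third $k\le r<s$.
\begin{center}\small
\begin{tabular}{lllcc}
$G$&$G/P_1$&$G/P_2$&$p$&$q$\\ \hline
$SL_n$ over $\R,\C,\mathbb H$&$l$-subspaces&$k$-subspaces, $k>l$&$n/k$&$n/l$\\
$Sp_{2n}(\R)$&lines&isotropic $k$-subspaces&$2n/k$&$2n-k+1$\\
$SO_0(r,s)$&isotropic lines&isotropic $k$-subspaces&$(r+s-2)/k$&$r+s-k-1$\\
split $G_2$&points of the quadric&lines of the hexagon&$5/2$&$3$\\
$E_{6(-26)}$&octonionic points&octonionic lines&$3/2$&$3$
\end{tabular}
\end{center}

Section 4 translates the case $SO_0(2,n+1)$ to Minkowski space. Write $x=(t,y)\in\R^{1+n}$ and $\eta(x)=-t^2+y\cdot y$, and use the same polynomial $\eta$ on $\C^{1+n}$. The light ray transform is
$$Lf(\theta,y)=\int_\R f(s,y+s\theta)\,ds,\qquad(\theta,y)\in\Sp^{n-1}\times\R^n .$$
We give $\Sp^{n-1}$ its probability measure, and write $|\Sp^n|$ for the surface area of $\Sp^n$. Estimates for $L$ without sharp constants were proved by Wolff \cite{W}.

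\begin{thm}\label{light}
For $n\ge2$,
$$\|Lf\|_{L^n(\Sp^{n-1}\times\R^n)}\le\big(\pi|\Sp^n|^{-1/n}\big)^{\frac{n-1}{n+1}}\,\|f\|_{L^{(n+1)/2}(\R^{1+n})}.$$
Equality holds if and only if $f(x)=a\,|\eta(x-z)|^{-2}$, where $a\in\C$, $z\in\C^{1+n}$ and $\eta(\operatorname{Im}z)<0$.
\end{thm}

\begin{nota}
The Cartan decomposition is $\fg=\fk\oplus\fp$, with involution $\sigma$, and $\ip{\cdot}{\cdot}$ is the Killing form on $\fp$. Restricted roots are regarded as vectors in the maximal abelian subspace $\fa\subset\fp$. For $\alpha>0$ put $\fp_\alpha=\{X-\sigma X:X\in\fg_\alpha\}$, so that $\fp=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha$.

The set of simple roots is $\Delta$. For $I\subset\Delta$, $\Sigma_I$ is the set of positive roots in the span of $I$. The simple roots of the Levi factor of $P$ form the set $I_P$. The vector $\varrho_P$ is orthogonal to $I_P$ and pairs positively with the other simple roots. If $P'\subset P$ then $\varrho_{P'}-\varrho_P\in\spn I_P$, so $\ip{\varrho_{P'}}{\varrho_P}=|\varrho_P|^2$. We write $R=|\varrho_Q|$ and $c=\sum_jc_j$.

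Functions on $G/P_j$ are also viewed as functions on $G/Q$, and $F^g(\xi)=F(g^{-1}\xi)$. Conditional expectation on the fibers of $\pi_j$ with respect to $\mu$ is $E_\mu[\,\cdot\,|\pi_j]$. Relative entropy is $D(\mu\|\mu')=\int\log(d\mu/d\mu')\,d\mu$. It is nonnegative, does not increase under push-forward, and is jointly weakly lower semicontinuous.
\end{nota}

\section{The inequality on a general flag manifold}

In this section the exponents are invariant. Besides structure theory \cite{K} and stochastic calculus, we need two known results.

\begin{lem}[{Formula for the Poisson kernel, \cite[Chapter VIII]{K}}]\label{poisson}
Define $H(g)\in\fa$ by the Iwasawa decomposition $g\in Ke^{H(g)}N$. For $k\in K$,
$$J_P(g,kP)=\exp\big(-\ip{\varrho_P}{H(g^{-1}k)}\big).$$
\end{lem}

Thus $J_P$ is real analytic, and \eqref{inv} gives
\begin{equation}\label{prod}
J(g,\cdot)=\prod_jJ_j(g,\cdot)^{c_j}.
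\end{equation}
By the chain rule, $J_P(gg',\xi)=J_P(g,\xi)J_P(g',g^{-1}\xi)$.

\begin{thm}[Furstenberg \cite{Fu}; see also {\cite[Chapter 10]{BQ}}]\label{furst}
Let $Y$ be a standard Brownian motion in $\fp$, and let $g_t\in G$ solve the Stratonovich equation $dg_t=g_t\circ dY_t$ with $g_0=e$. Almost surely, $(g_t)_*\nu$ converges weakly to a point mass as $t\to\infty$.
\end{thm}

\begin{defn}
For probability measures $\mu,\mu'$ on $G/Q$, put
$$\En_\mu(\mu')=\sum_jc_jD(\pi_{j*}\mu'\|\pi_{j*}\mu)-D(\mu'\|\mu),\qquad\En=\En_\nu,$$
whenever $D(\mu'\|\mu)$ is finite. Define $Z_P:G/P\to\fp$ by $Z_P(kP)=\Ad(k)\varrho_P$ for $k\in K$, and write $Z=Z_Q$. Call $\mu$ \emph{balanced} if $\int Z\,d\mu=0$.
\end{defn}

By \eqref{prod}, $\En=\En_{g_*\nu}$ for all $g$. Hence
\begin{equation}\label{crude}
\En(\mu)\le(c-1)\,D(\mu\|g_*\nu)\qquad\text{for every }g\in G.
\end{equation}
Theorem \ref{mainthm} reduces to the next three statements.

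\begin{prop}\label{entropy}
If $\mu=u\nu$ is a probability measure and $\log u$ is bounded, then $\En(\mu)\le0$.
\end{prop}

\begin{lem}\label{bary}
Let $G$ be simple and let $\mu\ll\nu$ be a probability measure. Then $(g^{-1})_*\mu$ is balanced for some $g\in G$.
\end{lem}

\begin{prop}\label{unique}
Let $G$ be simple and $Q\ne P_j\ne G$ for all $j$. Suppose that $\int f_j\,d\nu_j=1$ for all $j$, and that $\mu=\prod_jf_j^{c_j}\nu$ is a balanced probability measure. Then every $f_j$ equals $1$.
\end{prop}

Lemma \ref{bary} is proved in Section 6.

\begin{proof}[Proof of Theorem \ref{mainthm} assuming these statements]
By truncation and monotone convergence it is enough to prove the inequality when each $\log f_j$ is bounded and $\int f_j\,d\nu_j=1$. Let $\Lambda$ be the left side of \eqref{main}, and let $\mu=\Lambda^{-1}\prod f_j^{c_j}\nu$. Since $D(\pi_{j*}\mu\|f_j\nu_j)\ge0$,
$$\log\Lambda=\sum_jc_j\int\log f_j\,d\mu-D(\mu\|\nu)\le\En(\mu)\le0 .$$
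So $A=1$; this uses only Proposition \ref{entropy}.

By \eqref{prod}, the Poisson kernels give equality. Conversely, take an extremizer with $\int f_j\,d\nu_j=1$. Replacing each $f_j$ by $g^{-1}\cdot f_j$ replaces $\mu$ by $(g^{-1})_*\mu$. Choose $g$ by Lemma \ref{bary}. Proposition \ref{unique} gives $g^{-1}\cdot f_j=1$, that is, $f_j=J_j(g,\cdot)$.
\end{proof}

\subsection{Tilting a measure}

Let $h_P(eP)$ be the endomorphism of $\fp$ that vanishes on $\fa$ and multiplies $\fp_\alpha$ by $\ip{\varrho_P}{\alpha}$. Set $h_P(kP)=\Ad(k)h_P(eP)\Ad(k)^{-1}$, and write $h=h_Q$. These endomorphisms are symmetric and positive semidefinite. The positive roots sum, with multiplicities, to $\varrho_P$ plus an element of $\spn I_P$, so $\operatorname{tr}h_P=|\varrho_P|^2$.

\begin{lem}\label{deriv}
For $g\in G$ and $A\in\fp$,
$$\frac d{dt}\Big|_{0}\log J_P(ge^{tA},\cdot)=\ip{Z_P^g}{A},\qquad\frac d{dt}\Big|_0Z_P^{ge^{tA}}=-h_P^gA .$$
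\end{lem}

\begin{proof}
By the chain rule and $K$-equivariance, take $g=e$ and evaluate at $eP$. If $A\in\fa$, then $e^{tA}$ fixes $eP$ and $\log J_P(e^{tA},eP)=t\ip{\varrho_P}A$. If $A=X-\sigma X\in\fp_\alpha$, write $A=2X-B$ with $B=X+\sigma X\in\fk$. Then $H(e^{-tA})=O(t^2)$, and $e^{-tA}P$ agrees with $e^{tB}P$ to first order. So the derivative of $Z_P$ is $[B,\varrho_P]=-\ip{\varrho_P}\alpha A$.
\end{proof}

From $\ip{\varrho_Q}{\varrho_j}=|\varrho_j|^2$ and \eqref{inv} we obtain, at every point of $G/Q$,
\begin{equation}\label{key}
|Z|=R,\qquad\ip{Z-Z_j}{Z_j}=0,\qquad\sum_jc_j|Z_j|^2=R^2 .
\end{equation}
In particular $c\ge1$.

\begin{lem}\label{tilt}
Let $W$ be a Brownian motion in $\fp$ and $g_t$ a continuous adapted process in $G$. Let $\mu_t=r_t\mu$ be random probability measures such that $r_0=1$ and, at each point of $G/Q$,
\begin{equation}\label{sde}
dr_t=r_t\ip{Z^{g_t}-b_t}{dW_t},\qquad b_t=\int Z^{g_t}d\mu_t .
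\end{equation}
Put $w_{j,t}=E_{\mu_t}[Z^{g_t}-Z_j^{g_t}\,|\pi_j]$. Then $\int\chi\,d\mu_t$ is a martingale for every bounded $\chi$. For every bounded stopping time $\tau$,
\begin{align}
\E\,D(\mu_\tau\|\mu)&=\frac12\,\E\int_0^\tau(R^2-|b_t|^2)\,dt,\label{prodD}\\
\E\,\En_\mu(\mu_\tau)&=\frac12\,\E\int_0^\tau\Big(\sum_jc_j\int|w_{j,t}|^2d\mu_t-(c-1)|b_t|^2\Big)dt .\label{prodE}
\end{align}
\end{lem}

\begin{proof}
Each $r_t(\xi)$ is an exponential martingale with bounded integrand, so its moments are bounded uniformly in $\xi$ on bounded time intervals. This justifies the uses of Fubini's theorem. By It\^o's formula, $r_t\log r_t$ has drift $\frac12r_t|Z^{g_t}-b_t|^2$. Integrating against $\mu$ gives \eqref{prodD}.

The density of $\pi_{j*}\mu_t$ with respect to $\pi_{j*}\mu$ is $r_{j,t}=E_\mu[r_t|\pi_j]$. Averaging \eqref{sde} over fibers gives
$$dr_{j,t}=r_{j,t}\ip{Z_j^{g_t}+w_{j,t}-b_t}{dW_t}.$$
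The function $Z_j^{g_t}+w_{j,t}$ has $\mu_t$-mean $b_t$, and its two terms are orthogonal by \eqref{key}. So the $j$-th marginal entropy has drift
$$\frac12\Big(|\varrho_j|^2+\int|w_{j,t}|^2d\mu_t-|b_t|^2\Big).$$
Multiply by $c_j$, sum, and subtract \eqref{prodD}. The constants cancel by \eqref{key}.
\end{proof}

\subsection{Localization with feedback and the proof of Proposition \ref{entropy}}

The only negative term in \eqref{prodE} is the one containing $b_t$. We now choose $g_t$ so as to make it small.

Fix $\mu=u\nu$ with $\log u$ bounded, and fix $\lambda>1$. Take $Y$ and $g_t$ as in Theorem \ref{furst}, on a space with probability $\Qb$ and filtration $(\mathcal F_t)$. Put $\nu_t=(g_t)_*\nu$. By Lemma \ref{deriv} and It\^o's formula,
\begin{equation}\label{logJ}
d\log J(g_t,\cdot)=\ip{Z^{g_t}}{dY_t}-\tfrac12R^2dt .
\end{equation}
Hence $J(g_t,\xi)$ is a $\Qb$-martingale for each $\xi$.

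Along each path, define $\phi_t\in C(G/Q)$ by $\phi_0=0$ and
$$\frac{d\phi_t}{dt}=-(\lambda-1)\ip{Z^{g_t}}{b_t},\qquad b_t=\int Z^{g_t}d\mu_t,\qquad\mu_t=\frac{ue^{\phi_t}\nu_t}{\int ue^{\phi_t}d\nu_t}.$$
This is an ordinary differential equation whose right side is bounded and locally Lipschitz in $\phi$. It therefore has a unique global solution, which is adapted. The density $v_t=d\mu_t/d\nu_t$ satisfies $|\log v_t|\le C_t$ with $C_t$ nonrandom. Set
$$W_t=Y_t-\lambda\int_0^tb_s\,ds,\qquad M_t=\exp\Big(\lambda\int_0^t\ip{b_s}{dY_s}-\frac{\lambda^2}2\int_0^t|b_s|^2ds\Big).$$

\begin{lem}\label{feedback}
The martingale $M_t$ converges in $L^1(\Qb)$ to a limit $M_\infty$. Under $\Pb=M_\infty\Qb$, the process $W$ is a Brownian motion, \eqref{sde} holds, and
\begin{equation}\label{energy}
\E_\Pb D(\mu_t\|\nu_t)+(\lambda-\tfrac12)\,\E_\Pb\int_0^t|b_s|^2ds=D(\mu\|\nu).
\end{equation}
\end{lem}

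\begin{proof}
First work up to a fixed time $t$ under the probability $M_t\Qb$. As $|b_s|\le R$, Girsanov's theorem shows that $W$ is a Brownian motion. Let $\ell_s=e^{\phi_s}J(g_s,\cdot)$ and $n_s=\int\ell_s\,d\mu$, so that $r_s=\ell_s/n_s$. By \eqref{logJ},
$$d\ell_s=\ell_s\ip{Z^{g_s}}{dW_s+b_s\,ds},\qquad dn_s=n_s\ip{b_s}{dW_s+b_s\,ds}.$$
It\^o's formula for the quotient gives \eqref{sde}.

By \eqref{sde}, \eqref{logJ} and the product rule, $\int\log J(g_s,\cdot)\,d\mu_s$ has drift
$$\lambda|b_s|^2-\tfrac12R^2+\int\ip{Z^{g_s}}{Z^{g_s}-b_s}\,d\mu_s=\tfrac12R^2+(\lambda-1)|b_s|^2 .$$
Now
$$D(\mu_t\|\nu_t)=D(\mu_t\|\mu)+\int\log u\,d\mu_t-\int\log J(g_t,\cdot)\,d\mu_t ,$$
and the middle term has expectation $D(\mu\|\nu)$. With \eqref{prodD} this gives \eqref{energy} under $M_t\Qb$. Consequently
$$\E_\Qb[M_t\log M_t]=\frac{\lambda^2}2\,\E_\Qb\Big[M_t\int_0^t|b_s|^2ds\Big]\le\frac{\lambda^2D(\mu\|\nu)}{2\lambda-1}.$$
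So $M_t$ is uniformly integrable, and $\Pb$ agrees with $M_t\Qb$ on $\mathcal F_t$.
\end{proof}

The next lemma is an entropic form of the merging of conditional laws of Blackwell and Dubins \cite{BD}.

\begin{lem}\label{merge}
$\E_\Pb D(\mu_t\|\nu_t)\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
By Theorem \ref{furst}, $\nu_t\to\delta_\zeta$ for a random point $\zeta$. This holds almost surely for $\Qb$, and hence for $\Pb$. Since $\nu_t$ is a $\Qb$-martingale, it is the conditional law of $\zeta$ given $\mathcal F_t$ under $\Qb$.

Under $\Pb$, $\mu_t$ is a martingale of probability measures on a compact space, so it converges weakly almost surely to some $\mu_\infty$. Lower semicontinuity, Fatou's lemma and \eqref{energy} give $\E_\Pb D(\mu_\infty\|\delta_\zeta)<\infty$. Therefore $\mu_\infty=\delta_\zeta$. It follows that $\mu_t$ is the conditional law of $\zeta$ given $\mathcal F_t$ under $\Pb$, and so
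$$\E_\Pb D(\mu_t\|\nu_t)=\E_\Pb\log v_t(\zeta).$$
By Jensen's inequality,
$$\E_\Pb\log\frac{v_t(\zeta)M_t}{M_\infty}\le\log\E_\Qb[v_t(\zeta)M_t]=\log\E_\Qb\Big[M_t\int v_t\,d\nu_t\Big]=0 .$$
Thus
$$\E_\Pb D(\mu_t\|\nu_t)\le\E_\Pb\log\frac{M_\infty}{M_t}=\frac{\lambda^2}2\,\E_\Pb\int_t^\infty|b_s|^2ds .$$
By \eqref{energy}, the right side is the tail of a convergent integral.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
Let $u_j=d\pi_{j*}\mu/d\nu_j$. The difference $\En(\mu_t)-\En_\mu(\mu_t)$ is the integral against $\mu_t$ of the bounded function $\sum c_j\log u_j-\log u$. Its expectation is therefore $\En(\mu)$. By \eqref{prodE}, and then \eqref{crude} and \eqref{energy},
\begin{align*}
\En(\mu)&\le\E_\Pb\En(\mu_t)+\frac{c-1}2\,\E_\Pb\int_0^t|b_s|^2ds\\
&\le(c-1)\Big(\E_\Pb D(\mu_t\|\nu_t)+\frac{D(\mu\|\nu)}{2\lambda-1}\Big).
\end{align*}
Let $t\to\infty$, using Lemma \ref{merge}, and then let $\lambda\to\infty$.
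\end{proof}

\subsection{Identifying the extremizers: proof of Proposition \ref{unique}}

For an extremizer we hold $b_t$ exactly at zero for a short time. Then \eqref{prodE} forces every $w_{j,t}$ to vanish, and this can be differentiated along the flow. The resulting identities are rigid, in the following sense. The proof is postponed to Section 5.

\begin{lem}\label{rigid}
Let $G$ be simple and $Q\ne P_j\ne G$ for all $j$. Let $\mu'\ll\nu$ be a probability measure and $S$ an endomorphism of $\fp$. Suppose that for every $j$, almost everywhere with respect to $\mu'$,
$$E_{\mu'}[Z-Z_j|\pi_j]=0,\qquad E_{\mu'}[(Z-Z_j)\otimes(Z-Z_j)|\pi_j]=E_{\mu'}[h-h_j|\pi_j]\,S .$$
Then $S$ is the identity.
\end{lem}

\begin{proof}[Proof of Proposition \ref{unique}]
We may use \eqref{main} with $A=1$, and $(f_j)$ gives equality in it. Varying $f_j$ to $(1+\epsilon\chi)f_j$, with $\chi$ bounded, shows that $\pi_{j*}\mu=f_j\nu_j$.

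For continuous $\phi$, let $\mu^\phi=r\mu$ be the probability measure proportional to $e^\phi\mu$, and put $r_j=E_\mu[r|\pi_j]$. The functions $r_jf_j$ have integral one. Jensen's inequality and \eqref{main} give
\begin{equation}\label{max}
\En_\mu(\mu^\phi)=\int\log\frac{\prod_jr_j^{c_j}}r\,d\mu^\phi\le\log\int\prod_j(r_jf_j)^{c_j}d\nu\le0 .
\end{equation}

\emph{Step 1: a balanced flow.}
For $0\ne A\in\fp$, the function $\ip{hA}A$ is nonnegative and real analytic on the connected manifold $G/Q$. It is not identically zero, because $\fp$ is irreducible under $K$ and $h\neq0$. Hence $\int h\,d\mu$ is positive definite.

Let $\mathcal H\subset C(G/Q)$ be an $L^2$-Sobolev space of high order. By Lemma \ref{deriv} and the implicit function theorem, there is a smooth map $\phi\mapsto y(\phi)\in\fp$, defined near $0\in\mathcal H$, such that $y(0)=0$ and
\begin{equation}\label{bal}
\int Z^{\gamma(\phi)}d\mu^\phi=0,\qquad\gamma(\phi)=e^{y(\phi)}.
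\end{equation}
The equation
$$d\phi_t=\ip{Z^{\gamma(\phi_t)}}{dW_t},\qquad\phi_0=0,$$
has smooth coefficients in the Hilbert space $\mathcal H$. So it has a solution up to a stopping time $0<\tau\le1$, before which $\phi_t$ stays in a small ball. By \eqref{bal} and $|Z|=R$, the measures $\mu_t=\mu^{\phi_t}$ have density $r_t=e^{\phi_t-R^2t/2}$. They satisfy \eqref{sde} with $g_t=\gamma(\phi_t)$ and $b_t=0$.

Say that a smooth function $F(\phi)$ \emph{vanishes on the flow} if, almost surely, $F(\phi_t)=0$ for all $0\le t<\tau$. For $A\in\fp$, let $X_AF$ be the derivative of $F$ at $\phi$ in the direction $\ip{Z^{\gamma(\phi)}}A$. The quadratic variation of $F(\phi_t)$ is $\int\sum_i|X_{A_i}F|^2dt$, where $(A_i)$ is an orthonormal basis of $\fp$. Therefore
\begin{equation}\label{prop}
\text{if $F$ vanishes on the flow, then so does every $X_AF$.}
\end{equation}

\emph{Step 2: the motion of the center of mass.}
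By \eqref{prodE} and \eqref{max}, $w_{j,t}=0$ for almost every $t<\tau$. By continuity, for each $\chi\in C(G/P_j)$ the function
$$F_\chi(\phi)=\int\chi\,(Z^\gamma-Z_j^\gamma)\,e^\phi d\mu,\qquad\gamma=\gamma(\phi),$$
vanishes on the flow. Decompose $\gamma^{-1}X_A\gamma=SA+BA$, with $SA\in\fp$ and $BA\in\fk$; here $S$ and $B$ depend on $\phi$. Since $Z^{gk}=\Ad(k^{-1})Z^g$ for $k\in K$, and likewise for $Z_j$, Lemma \ref{deriv} gives
$$X_AF_\chi=\int\chi\,\Big((Z^\gamma-Z_j^\gamma)\ip{Z^\gamma}A-(h^\gamma-h_j^\gamma)SA\Big)e^\phi d\mu-[BA,F_\chi].$$
This vanishes on the flow by \eqref{prop}. There we may drop the last term. We may also replace $\ip{Z^\gamma}A$ by $\ip{Z^\gamma-Z_j^\gamma}A$, because $Z_j^\gamma$ is constant on fibers.

Let $\chi$ run over a countable dense set. We find that $\mu'=(\gamma(\phi_t)^{-1})_*\mu_t$ and $S(\phi_t)$ satisfy the hypotheses of Lemma \ref{rigid}. Thus $S$ is the identity on the flow.

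\emph{Step 3: the Poisson integral is constant.}
Put $\psi(\phi)=\phi-\log J(\gamma(\phi),\cdot)$. Then $X_A\psi=\ip{Z^\gamma}{A-SA}$ vanishes on the flow. Also $A\mapsto X_Ay$ is invertible on the flow, since $S$ is invertible and $y\mapsto e^yK$ is a diffeomorphism onto $G/K$. For a multi-index $\beta$ define
$$U_\psi(y)=\int e^\psi J(e^y,\cdot)\,d\mu,\qquad F_\beta(\phi)=(\partial_y^\beta U_{\psi(\phi)})(y(\phi)).$$
If $|\beta|=1$, then $F_\beta=0$ by \eqref{bal} and Lemma \ref{deriv}. On the flow,
$$X_AF_\beta=\sum_iF_{\beta+e_i}X_Ay_i .$$
By \eqref{prop} and induction, every $F_\beta$ with $|\beta|\ge1$ vanishes on the flow. At $t=0$ this says that all derivatives of the real analytic function $U_0$ vanish at $y=0$. So $U_0=1$.

Writing $\mu=u\nu$, we have shown that $\int u\,d(g_*\nu)=1$ for all $g$. The same is true of the convolution $u'$ of $u$ with any continuous probability density on $K$. The function $u'$ is continuous, and $(ke^{tA})_*\nu\to\delta_{kQ}$ when $A$ lies in the open positive chamber. Hence $u'=1$. It follows that $u=1$, and $f_j\nu_j=\pi_{j*}\mu=\nu_j$.
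\end{proof}

\section{Radon transforms between generalized Grassmannians}

The necessity of \eqref{cond} comes from the asymptotics of the Poisson kernel. Recall that $A\in\fa$ is dominant if $\ip A\alpha\ge0$ for all $\alpha\in\Delta$.

\begin{lem}\label{asym}
If $A$ is dominant, then for almost every $\xi\in G/P$,
$$\log J_P(e^{-tA},\xi)=-t\ip{\varrho_P}A+O_\xi(1)\qquad(t\to+\infty).$$
\end{lem}

\begin{proof}
Almost every $\xi$ has the form $\bar nP$ with $\bar n\in\sigma(N)$. The elements $\bar n_t=e^{tA}\bar ne^{-tA}$ remain bounded. Applying the chain rule to $\bar n^{-1}e^{-tA}=e^{-tA}\bar n_t^{-1}$ at $eP$ gives
$$J_P(\bar n^{-1},eP)\,J_P(e^{-tA},\xi)=e^{-t\ip{\varrho_P}A}J_P(\bar n_t^{-1},eP).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{polytope}]
Put $\kappa=\sum c_j\varrho_j$, so that \eqref{cond} reads $\ip\kappa{\varrho_i}\le|\varrho_i|^2$. Take $f_j=J_j(e^{t\varrho_i},\cdot)$, which has integral one. After the substitution $\xi\mapsto e^{t\varrho_i}\xi$, the left side of \eqref{main} becomes
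$$\int J(e^{-t\varrho_i},\cdot)\prod_jJ_j(e^{-t\varrho_i},\cdot)^{-c_j}d\nu .$$
By Lemma \ref{asym} the integrand is $\exp\big(t(\ip\kappa{\varrho_i}-|\varrho_i|^2)+O_\xi(1)\big)$. Fatou's lemma shows that \eqref{cond} is necessary.

For the converse, note that $\ip{\varrho_i}{\varrho_j}\ge0$, so \eqref{cond} and $c_j\ge0$ define a compact polytope. By H\"older's inequality, the exponents for which $A=1$ is admissible form a convex set. It therefore suffices to treat a nonzero vertex.

Let $\Gamma=\{j:c_j>0\}$, let $Q'=\bigcap_{j\in\Gamma}P_j$, and let $\alpha_j$ be the simple root missing from $I_{P_j}$. The vectors $\varrho_j$, $j\in\Gamma$, form a basis of $I_{Q'}^\perp$. This space contains $\kappa$ and $\varrho_{Q'}$. For $j\in\Gamma$, condition \eqref{cond} says that $\ip{\varrho_{Q'}-\kappa}{\varrho_j}\ge0$.

We claim that \eqref{cond} is strict for $i\notin\Gamma$. The orthogonal projection of $\varrho_i$ on $I_{Q'}^\perp$ is
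$$\varrho_i'=\varrho_i-\sum_{\beta\in I_{Q'}}s_\beta\beta .$$
Here $s_\beta\ge0$, because the inverse Gram matrix of a set of simple roots has nonnegative entries. Hence $\ip{\varrho_i'}{\alpha_j}\ge0$ for $j\in\Gamma$, which means that $\varrho_i'$ is a nonnegative combination of the $\varrho_j$, $j\in\Gamma$. It follows that
$$\ip\kappa{\varrho_i}\le\ip{\varrho_{Q'}}{\varrho_i}<\ip{\varrho_{Q'\cap P_i}}{\varrho_i}=|\varrho_i|^2 .$$
The middle inequality is strict since $\varrho_{Q'\cap P_i}-\varrho_{Q'}$ is a sum of positive roots which includes $\alpha_i$. This proves the claim.

At a vertex at least $m$ constraints are active. So \eqref{cond} is an equality for every $i\in\Gamma$, and $\kappa=\varrho_{Q'}$. Theorem \ref{mainthm} for $Q'$ and $(P_j)_{j\in\Gamma}$ now gives $A=1$, as $\nu$ projects to $\nu_{Q'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{radon}]
The vector $\varrho_Q$ is a unique combination of $\varrho_1$ and $\varrho_2$, and pairing with $\alpha_1,\alpha_2$ shows that both coefficients are positive. They give equality in \eqref{cond}. As $G$ is simple, $\ip{\varrho_1}{\varrho_2}>0$, so both are less than one. The nonzero vertices found above are $(1,0)$, $(0,1)$ and this invariant pair. The description of the bounded transforms follows by duality.

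Suppose $\|Tf\|_q=\|f\|_p=1$. Then $(|f|^p,(T|f|)^q)$ is an extremizer of \eqref{main}, so $|f|=J_1(g,\cdot)^{1/p}$. Also $|Tf|=T|f|$ almost everywhere, so $f/|f|$ is essentially constant on almost every fiber of $\pi_2$. As a function on $K$, it is thus right invariant under both $K\cap P_1$ and $K\cap P_2$. These subgroups generate $K$, because $I_{P_1}\cup I_{P_2}=\Delta$. Hence $f/|f|$ is constant. The converse follows from \eqref{prod} and duality.
\end{proof}

\section{The light ray transform}

Write points of $\R^2\times\R^{n+1}$ as $X=(X',X'')$, and let $\mathcal B$ be the symmetric bilinear form with $\mathcal B(X,X)=-|X'|^2+|X''|^2$. Let $G=SO_0(2,n+1)$ and $K=SO(2)\times SO(n+1)$.

The space $G/P_1$ of isotropic lines is $(\Sp^1\times\Sp^n)/\pm1$. An isotropic plane is the graph of a linear isometry from $\R^2$ into $\R^{n+1}$. So the space $G/P_2$ of isotropic planes is the unit tangent bundle of $\Sp^n$. The restricted roots are $\pm e_1\pm e_2$, with multiplicity one, and $\pm e_1,\pm e_2$, with multiplicity $n-1$. Hence
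$$\varrho_1=(n+1)e_1,\qquad\varrho_2=n(e_1+e_2),\qquad\varrho_Q=(n+1)e_1+(n-1)e_2 ,$$
and the invariant pair is $p=\frac{n+1}2$, $q=n$.

For $x=(t,y)$ put
$$X'(x)=\Big(t,\frac{1+\eta(x)}2\Big),\qquad X''(x)=\Big(y,\frac{1-\eta(x)}2\Big),\qquad\Omega(x)=|X'(x)|^2 .$$
Then $\mathcal B(X(x),X(\tilde x))=-\frac12\eta(x-\tilde x)$. The map $x\mapsto[X(x)]$ is a bijection onto the isotropic lines on which $X'_2+X''_{n+1}\ne0$, a set of full measure. To $f$ on $\R^{1+n}$ associate $F([X(x)])=\Omega(x)f(x)$.

\begin{lem}\label{transfer}
$\|f\|_p^p=\pi|\Sp^n|\,\|F\|_p^p$ and $\|Lf\|_q^q=\pi^n|\Sp^n|\,\|TF\|_q^q$.
\end{lem}

\begin{proof}
The map $X$ is isometric for $\eta$ and $\mathcal B$, and takes values in the null cone. So the product Lorentz metric of $\Sp^1\times\Sp^n$ pulls back under $X/\sqrt\Omega$ to $\Omega^{-1}\eta$. Thus $d\nu_1=(\pi|\Sp^n|)^{-1}\Omega^{-(n+1)/2}dx$, which is the first identity.

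Put $w=(1+|y|^2)/2$. On the ray $(s,y+s\theta)$ the map $X$ is affine in $s$, with $X'=(s,w+s\,y\cdot\theta)$, so its image spans an isotropic plane. The argument of $X'$ changes at the rate $w/\Omega$ and sweeps out an angle $\pi$. At this plane, therefore,
$$TF=\pi^{-1}w\,Lf(\theta,y).$$
The corresponding isometry sends $(0,1)$ to the stereographic image $\varsigma(y)=X''(0,y)/w\in\Sp^n$. It sends $(1,0)$ to the unit tangent vector $w\,d\varsigma_y(\theta)$. Stereographic projection is conformal with factor $1/w$, so $d\nu_2=|\Sp^n|^{-1}w^{-n}dy\,d\theta$. This gives the second identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{light}]
The inequality follows from Corollary \ref{radon} and Lemma \ref{transfer}. By Lemma \ref{poisson},
$$J_1(g,[X])=\big(|X'|/|(g^{-1}X)'|\big)^{n+1}.$$
So equality holds exactly for the multiples of
$$|(g^{-1}X(x))'|^{-2}=|\mathcal B(X(x),E_1+iE_2)|^{-2},$$
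where $E_1,E_2$ is an orthonormal basis of an arbitrary negative definite plane.

The vector $E_1+iE_2$ is isotropic. The functional $X_2'+X_{n+1}''$ does not vanish on it, since this functional is the pairing with a real isotropic vector, while the orthogonal complement of the plane is positive definite. Hence $E_1+iE_2$ is a multiple of $X(z)$ for some $z\in\C^{1+n}$. Conversely, $\mathcal B(X(z),X(\bar z))=2\eta(\operatorname{Im}z)$. So the real and imaginary parts of $X(z)$ span a negative definite plane exactly when $\eta(\operatorname{Im}z)<0$. Finally, $\mathcal B(X(x),X(z))=-\frac12\eta(x-z)$.
\end{proof}

\section{The fibers determine the motion of the center of mass}

This section proves Lemma \ref{rigid}, so $G$ is simple and $Q\ne P_j\ne G$.

Let $I_j'$ be the union of those components of $I_{P_j}$, in the Dynkin diagram, that are not contained in $I_Q$. The root spaces $\fg_{\pm\alpha}$, $\alpha\in\Sigma_{I_j'}$, generate a semisimple ideal $\fl_j$ of the Levi algebra of $P_j$. It has one simple factor for each component of $I_j'$. The connected group with Lie algebra $\fl_j\cap\fk$ is transitive on the fiber $P_j/Q$. Put
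$$V_j=\fl_j\cap\fp=\spn I_j'\oplus\bigoplus_{\alpha\in\Sigma_{I_j'}}\fp_\alpha .$$

\begin{lem}\label{scalar}
An endomorphism $\Phi$ of $\fp$ that preserves $\Ad(k)V_j$ for all $k\in K$ and all $j$ is a scalar.
\end{lem}

\begin{proof}
We first show that the sets $I_j'$ cover $\Delta$. Let $\alpha\in\Delta\setminus I_Q$, and suppose that $\alpha$ lies in no $I_{P_j}$. Then $\alpha$ has the same positive coefficient in $\varrho_Q$ and in each $\varrho_j$, so \eqref{inv} forces $c=1$. But $|\varrho_j|<R$ for all $j$, which contradicts \eqref{key}. So $\alpha\in I_j'$ for some $j$. This $I_j'$ also contains every component of $I_Q$ adjacent to $\alpha$. The diagram is connected, so all of $\Delta$ is covered.

Consequently $U=\sum_jV_j$ is the sum of $\fa$ and of the spaces $\fp_\alpha$ with $\alpha\in\bigcup_j\Sigma_{I_j'}$. Every root is conjugate under the Weyl group to a dominant root. A dominant root involves all the simple roots, so it lies in no $\Sigma_{I_j'}$. The intersection of the Weyl translates of $U$ is therefore $\fa$. Thus $\Phi$ preserves $\Ad(k)\fa$ for all $k\in K$.

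For $0\neq X\in\fg_\alpha$ and small $t\ne0$, the element $k=e^{t(X+\sigma X)}$ fixes $\fa\cap\alpha^\perp$ and moves $\alpha$ out of $\fa$. Hence $\fa\cap\Ad(k)\fa=\fa\cap\alpha^\perp$, and $\Phi|_\fa$ preserves every root hyperplane. Every root is then an eigenvector of the transpose of $\Phi|_\fa$. The sum of two adjacent simple roots is a root, so all the eigenvalues agree and $\Phi|_\fa$ is a scalar.

The same applies on each $\Ad(k)\fa$, and these subspaces cover $\fp$. So every nonzero vector is an eigenvector of $\Phi$, and $\Phi$ is a scalar.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rigid}]
Fix $j$. Let $x=kP_j$ be a point at which both hypotheses hold and at which the conditional measure of $\mu'$ is absolutely continuous on the fiber. Such points form a set of positive $\nu_j$-measure. Write the second hypothesis at $x$ as $C=\bar hS$; both $C$ and $\bar h$ are symmetric. We show that the transpose $S^{\mathsf T}$ preserves $\Ad(k)V_j$. By equivariance we may take $k=e$.

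On the fiber, $Z-Z_j$ runs over the orbit of $\varrho_Q-\varrho_j\in V_j$ under the group of $\fl_j\cap\fk$. This vector has a nonzero component in each simple factor of $\fl_j$. The $\fp$-part of each factor is irreducible under the compact subgroup of that factor. So the orbit spans $V_j$. By analyticity, every subset of the fiber of positive measure already spans $V_j$. Hence $C$ has range $V_j$.

Next we show that $\bar h$ vanishes on $V_j^\perp$. Every $A\in V_j^\perp$ can be written $A=A_0+B$, where $B\in\fk$ and $e^{tA_0}$ fixes the fiber pointwise. There are two cases to check.
\begin{itemize}
\item If $A\in\fa$ is orthogonal to $I_j'$, take $A_0=A$. It lies in the Lie algebra of $Q$ and commutes with $\fl_j$.
\item If $A=X-\sigma X\in\fp_\alpha$ with $\alpha\notin\Sigma_{I_j'}$, take $A_0=2X$. It lies in the Lie algebra of $Q$, and it either belongs to the nilradical of $P_j$ or commutes with $\fl_j$.
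\end{itemize}
By Lemma \ref{deriv} and equivariance, $(h-h_j)A=[B,Z-Z_j]$ on the fiber. The conditional mean of the right side is zero by the first hypothesis. So $\bar hA=0$, and the range of $\bar h$ is contained in $V_j$.

Transposing gives $C=S^{\mathsf T}\bar h$. Comparing dimensions, $\bar h$ has range exactly $V_j$, and $S^{\mathsf T}V_j=V_j$.

The condition $S^{\mathsf T}\Ad(k)V_j\subset\Ad(k)V_j$ is real analytic in $k$ and holds on a set of positive measure. It therefore holds on all of the connected group $K$. By Lemma \ref{scalar}, $S$ is a scalar. Finally, $C$ and $\bar h$ both have trace $R^2-|\varrho_j|^2>0$, so the scalar is one.
\end{proof}

\section{Absolutely continuous measures can be balanced}

Lemma \ref{bary} is the usual barycenter construction, as in \cite{BCG,CF}. We include the argument since no regularity of the density is assumed.

\begin{proof}[Proof of Lemma \ref{bary}]
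The function $\Psi(gK)=\int\log J(g,\cdot)\,d\mu$ is smooth on $G/K$. By Lemma \ref{deriv} and $h\ge0$, the function $\log J(\cdot,\xi)$ is concave along geodesics, with slope at most $R$ in absolute value. So $\Psi$ is concave along geodesics.

Every ray from $eK$ has the form $t\mapsto ke^{-tA}K$ with $A\ne0$ dominant. Since $G$ is simple, $\ip{\varrho_Q}A>0$. By Lemma \ref{asym} and concavity, the slope of $\log J(ke^{-tA},\xi)$ tends to $-\ip{\varrho_Q}A$ for almost every $\xi$. As $\mu\ll\nu$, dominated convergence shows that $\Psi\to-\infty$ along the ray.

The closed convex set $\{\Psi\ge0\}$ thus contains $eK$ but no ray from $eK$, so it is compact. Hence $\Psi$ attains its maximum at some $gK$. There its gradient $\int Z^g\,d\mu$ vanishes, which says that $(g^{-1})_*\mu$ is balanced.
\end{proof}

\end{document}
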